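# Fully Dynamic Vertex and Edge Connectivity for All Cuts of Subpolynomial Size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We maintain exact $s$–$t$ connectivity and global connectivity, up to a threshold $c$, in an undirected graph under edge insertions and deletions. For edge connectivity the algorithm is deterministic and takes $\mathrm{poly}(c)\,n^{o(1)}$ amortized time per operation. For vertex connectivity it is randomized and takes $2^{O(\sqrt{\log n\log c})}n^{o(1)}$. Both bounds are subpolynomial for every $c=n^{o(1)}$, and this range is optimal under the OMv conjecture. Subpolynomial time was previously known only for $c=(\log n)^{o(1)}$ for $s$–$t$ edge connectivity, and only for $c\le2$ for vertex connectivity. The main tool is the representative-sets method of Kratsch and Wahlström, which we apply to graphs too large to read.

## 1. Introduction

Let $G$ be a simple undirected graph on $n$ vertices that undergoes edge insertions and deletions. Let $\lambda(s,t)$ be the maximum number of edge-disjoint $s$–$t$ paths, and $\kappa(s,t)$ the maximum number of internally vertex-disjoint ones. Fix a threshold $1\le c\le n$. A query names two distinct vertices and asks for $\min(c,\lambda(s,t))$ or $\min(c,\kappa(s,t))$.

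### Previous results

**Pairwise edge connectivity.** Jin and Sun [16] achieved deterministic $n^{o(1)}$ worst-case time for $c=(\log n)^{o(1)}$. Their dependence on $c$ is at least exponential. Liu [22, §1.3] raised the problem of making it polynomial.

**Global edge connectivity.** Jin, Sun and Thorup [17] achieved $n^{o(1)}$ time for $c=(\log n)^{o(1)}$. El-Hayek, Henzinger and Li [8] extended the range to $c=2^{O(\log^{3/4-\varepsilon}n)}$. Without a threshold, Kenneth-Mordoch and Krauthgamer [19] achieve $\tilde O(n^{12/13})$.

**Vertex connectivity.** Polylogarithmic time is known for $c\le2$ [13, 14]. Testing 3- and 4-connectivity takes $O(n)$ and $O(n\alpha(n))$ time per update [9], and testing $c$-connectivity takes $O(n^{1.575}+c^2n)$ [23]. With insertions only, Adena, Henzinger, Kern and Rutschmann [1] recently maintained the global vertex connectivity $\kappa$ in $O(\kappa^4\log^2n)$ amortized time. See [1, 4] for current surveys. To our knowledge, no fully dynamic subpolynomial bound was known for general graphs even for $c=3$.

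### New results

Amortized time $\tau$ means that $q$ operations on a graph with $m$ initial edges take total time $(n+m+q)\tau$, including preprocessing. We assume $q=n^{O(1)}$.

**Theorem 1.** There is a deterministic data structure that supports edge insertions, edge deletions and queries for $\min(c,\lambda(s,t))$ in $\mathrm{poly}(c)\,n^{o(1)}$ amortized time. If $\lambda(s,t)<c$, it also returns a minimum cut.

**Theorem 2.** There is a Monte Carlo data structure that supports edge insertions, edge deletions and queries for $\min(c,\kappa(s,t))$ in $2^{O(\sqrt{\log n\log c})}\,n^{o(1)}$ amortized time. If $s,t$ are nonadjacent and $\kappa(s,t)<c$, it also returns a minimum vertex cut. The guarantees hold with high probability for every fixed sequence of operations.

Because the correct values are unique, Theorem 2 also holds against an adaptive adversary who sees only the values.

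**Corollary 3.** Within the same respective bounds one can maintain $\min(c,\lambda(G))$ and $\min(c,\kappa(G))$, where $\lambda(G)$ and $\kappa(G)$ are the global edge and vertex connectivity.

A standard reduction (Section 6) shows that, under the OMv conjecture, neither query problem admits subpolynomial time for $c=n^{\varepsilon}$. Our bounds are amortized, whereas that of [16] is worst-case. We do not obtain polylogarithmic dependence on $n$.

### Method

Kratsch and Wahlström [21] encode each vertex as a triple in the direct sum of a uniform matroid and two gammoids. A representative family of these triples contains every vertex that is indispensable for some terminal cut. Any other vertex is irrelevant and can be bypassed. Repeating this shrinks a graph to size polynomial in its number of terminals.

We store such a kernel at every small-boundary cluster of a dynamic expander hierarchy. A cluster may consist of polynomially many subclusters, so we cannot read it when its kernel needs recomputing. However, every relevant cut leaves almost all subclusters on one side. A local flow computation therefore finds a small part of the cluster that suffices, and we kernelize that part (Sections 3 and 4).

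A small vertex cut can cross many edges, so an edge-based hierarchy does not detect it. Section 5 splits high-degree vertices so that small vertex cuts become small edge cuts.

Cut covering was previously combined with static well-linked decompositions in [3, 22].

## 2. Tools

By restarting whenever $n+m+q$ doubles, we may assume that this quantity is known within a constant factor. We start from the empty graph and insert the initial edges. We write $\delta(U)$ for the set of edges leaving $U$, and $N(U)$ and $N[U]$ for the open and closed neighbourhoods.

**Tool A (cut covering).** Given a digraph and disjoint vertex sets $I,O$, one can compute in polynomial time a set of $O((|I|+|O|)^3)$ vertices that contains a minimum $(I',O')$-vertex cut for all $I'\subseteq I$ and $O'\subseteq O$. These cuts may meet $I'\cup O'$.

This is [21, Theorem 3]. Koana and Kumabe [20, Theorem 1.2] made the algorithm deterministic.

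**Tool B (expander hierarchy; [10, §1.1 and Corollary 1.2]).** Let $A$ be an unweighted graph on $N$ vertices under edge updates. A deterministic algorithm with $N^{o(1)}$ amortized update time explicitly maintains a rooted forest $\mathcal T$ of depth $O(\log N)$ with these properties.

- Its leaves are the vertices of $A$, and it has one tree per component of $A$.
- Call each tree vertex $U$ a *cluster*, and write $U$ also for its set of leaves. The tree edge above $U$ has weight $|\delta_A(U)|$.
- For an integer $Q=N^{o(1)}$, every 2-colouring of $A$ with at most $k$ bichromatic edges extends to $\mathcal T$ so that the bichromatic tree edges have total weight at most $Qk$.

The last property is the cut form of being a tree flow sparsifier. A tree edge of weight zero lies above an entire component, so we may assume that it is not bichromatic.

**Tool C (spanning forests [11, 13]).** A spanning forest and its Euler tours can be maintained deterministically in polylogarithmic amortized time. Each update changes at most two forest edges and causes $O(1)$ splits and concatenations of tours.

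**Tool D (expander decomposition and pruning [24]).** A graph is a $\phi$-expander if $|\delta(S)|\ge\phi\operatorname{vol}(S)$ for every $S$ with at most half the total volume.

1. For some $\phi=1/\Theta(\log^3n)$, one can partition the vertices of a graph into sets inducing $\phi$-expanders, with at most half the edges between sets. This takes near-linear time and succeeds with high probability.
2. Suppose an $m$-edge $\phi$-expander undergoes at most $\phi m/10$ deletions. One can maintain a growing *pruned* vertex set such that, after $i$ deletions, it has volume at most $8i/\phi$ and the other vertices induce a $\phi/6$-expander. The total time is $O(i\phi^{-2}\log m)$.

## 3. Two compression lemmas

Every vertex has a weight $w(v)\in\{1,c\}$. Let $F$ be a graph with a set $T$ of terminals. A *signing* is a map $\sigma:V(F)\to\{-,0,+\}$ such that no edge joins $-$ to $+$. Its *trace* is $\sigma|_T$. Its *cut* is the set of nonterminals with value $0$, and its *cost* is the weight of its cut. It is *cheap* if its cost is less than $c$.

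**Lemma 4 (kernel).** In time $\mathrm{poly}(|V(F)|,c)$ one can compute a graph $F'$ with $T\subseteq V(F')\subseteq V(F)$ and $O((c|T|)^3)$ vertices such that:

- (a) every signing of $F'$ extends to a signing of $F$ with the same cut;
- (b) for every cheap signing of $F$, some signing of $F'$ has the same trace and no greater cost.

*Proof.* Direct each edge of $F-T$ both ways, and replace each nonterminal $v$ by $w(v)$ twins. For each terminal $t$, add $c$ twin sources with arcs to all twins of the nonterminal neighbours of $t$. Also add $c$ twin sinks with arcs from those vertices. Apply Tool A to the sources and sinks.

Let $Z$ consist of $T$ and the nonterminals with a twin in the covering set. The graph $F'$ has vertex set $Z$. Two vertices are adjacent in $F'$ if $F$ has a path between them with no inner vertex in $Z$.

(a) The neighbourhood of a component of $F-Z$ is a clique in $F'$, so it does not contain both signs. Give the component the nonzero sign in its neighbourhood, or $+$ if there is none.

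(b) Let $\sigma$ be cheap. Let $I'$ be the sources of its negative terminals and $O'$ the sinks of its positive terminals. The twins of its cut form an $(I',O')$-cut. Hence the covering set contains a minimum $(I',O')$-cut of size at most $\operatorname{cost}(\sigma)<c$.

A minimal cut contains all or none of each twin class, so this cut contains no source or sink. It corresponds to a set $X\subseteq Z\setminus T$ with $w(X)\le\operatorname{cost}(\sigma)$. No component of $F-T-X$ is adjacent to terminals of both signs. Thus $\sigma|_T$ extends to a signing of $F$ with cut $X$. This signing has no zero outside $Z$, so its restriction to $Z$ is a signing of $F'$. ∎

The next lemma does not read all of $F$. Its proof is related to the trimming procedure of [24].

**Lemma 5 (local compression).** Suppose that some vertices of $F$ are *blocked* and that all others have degree at most $p$. We may probe a terminal or a previously returned vertex. A probe either reports that the vertex is blocked or returns its neighbours.

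With $\mathrm{poly}(|T|,p,c)$ time and probes, one can compute a graph $F'$ whose vertices are $T$, some other vertices of $F$, and one auxiliary vertex of weight $c$, such that:

- (a) for every cheap signing of $F'$, some signing of $F$ has the same trace and cut;
- (b) if, in a signing of $F$, one of the signs $-,+$ is taken by at most $p$ vertices, all unblocked, then some signing of $F'$ has the same trace and no greater cost.

*Proof.* The function
$$h(P)=w(N(P)\setminus T)=w(N[P]\setminus T)-w(P\setminus T)$$
is submodular. Let $T_0$ be the set of unblocked terminals. Among the sets of unblocked vertices that contain $T_0$, let $P$ minimize
$$(p+1)h(P)+|P|. \tag{1}$$
The choice $T_0$ shows that the minimum is at most $D=(p+1)cp|T|+|T|$.

To find $P$, use a network with two nodes $v',v''$ per vertex and these arcs:

- source $\to t'$ of infinite capacity, for $t\in T_0$;
- $v'\to u''$ of infinite capacity, for unblocked $v$ and $u\in N[v]$;
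- $v''\to v'$ of capacity $(p+1)w(v)$, for $v\notin T$;
- $v'\to$ sink, of capacity $1$ if $v$ is unblocked and infinite otherwise.

In a finite cut, the set of $v$ with $v'$ on the source side is a feasible set for (1). The cheapest cut giving that set has capacity (1). So at most $D$ augmentations find $P$.

Stop each search for an augmenting path at the first node $v'$ whose sink arc is unsaturated. Then adjacency lists are scanned only for saturated vertices, of which there are at most $D$. This gives the claimed time bound.

Let $F'$ have vertex set $T\cup N[P]\cup\{z\}$, where $w(z)=c$. It contains all edges of $F$ with an end in $P$, and an edge from $z$ to every other vertex outside $P$.

(a) A cheap signing has $\sigma(z)\ne0$. Give this sign to all vertices of $F$ missing from $F'$. All vertices outside $P$ then have values in $\{0,\sigma(z)\}$, and all edges meeting $P$ are in $F'$. So the result is a signing of $F$.

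(b) By symmetry, assume that the set $C$ of negative vertices is unblocked and $|C|\le p$. Comparing $P$ with $P\cup C$ in (1) gives $h(P\cup C)\ge h(P)-p/(p+1)$. By integrality, $h(P\cup C)\ge h(P)$. Submodularity now gives
$$h(P\cap C)\le h(C)\le\operatorname{cost}(\sigma).$$

Note that $C\cap T\subseteq P$. Keep the values on $T$. Put $-$ on $P\cap C$, put $0$ on $N(P\cap C)\setminus T$, and put $+$ on the remaining nonterminals, including $z$. No terminal adjacent to $C$ is positive, so this is a signing of $F'$. Its cost is $h(P\cap C)$. ∎

## 4. Maintaining kernels in the hierarchy

### Splittings

A *splitting* of $G$ is a graph $A$ of the following form. To distinguish it from $G$, we call its vertices *nodes* and its edges *links*.

Each vertex of $G$ has one or more *copies* in $A$, one of which is its *home*. Each edge $uv$ has an *edge node*, adjacent to exactly one copy of $u$ and one copy of $v$. Every other link joins two copies of the same vertex.

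The *label* of a link is the vertex whose copy it touches. A node *carries* $v$ if it is a copy of $v$ or the node of an edge at $v$. Both ends of a link carry its label. We require:

> **(S)** Within each component of $A$, the nodes carrying $v$ are connected by links labelled $v$.

For a node set $U$, let $G_U$ be the subgraph of $G$ formed by the vertices carried by $U$ and the edges whose nodes lie in $U$.

Let $Y$ be a component of $A$ and let $X\subseteq V(G_Y)$. An *$X$-colouring* of $Y$ assigns $-$ or $+$ to each node so that, for every $v\notin X$, all nodes carrying $v$ have the same colour. We call this the colour of $v$.

Giving value $0$ to $X$ turns an $X$-colouring into a signing of $G_Y$, and every signing arises in this way. So for $s,t\notin X$, the set $X$ is an $s$–$t$ cut of $G_Y$ exactly when some $X$-colouring gives $s$ and $t$ different colours.

**Proposition 6.** Let $A$ be a splitting with maximum degree at most $k$, using nodes from a pool of size $n^{O(1)}$. Suppose that $A$ and $G$ change in batches, after each of which these conditions hold. There is a deterministic data structure using $\mathrm{poly}(c,k)\,n^{o(1)}$ amortized time per pool node, link update and query, with the following guarantee.

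A query gives vertices $s,t$ whose homes lie in the same component $Y$. It returns either nothing or an $s$–$t$ cut of $G_Y$ of weight less than $c$. If some $X$-colouring of $Y$ gives $s,t\notin X$ different colours, has $w(X)<c$, and has at most $k$ bichromatic links, then the query returns a cut of weight at most $w(X)$.

*Proof.* Maintain the forest of Tool B and put $b=Qk$. A cluster $U$ is *small* if $|\delta(U)|\le b$. Leaves and roots are small. The *pieces* of a small nonleaf cluster are its topmost small proper descendants. They partition its leaves.

Let $T_U$ be the set of labels of $\delta(U)$. During a query, we also put $s$ in $T_U$ if its home is in $U$, and likewise for $t$. By (S), a vertex carried both inside $U$ and elsewhere in the same component belongs to $T_U$. Consequently:

> **(∗)** If $W$ is a piece of $U$, then a vertex of $G_W$ outside $T_W$ is carried by no other piece and is not in $T_U$. Moreover, $T_U\subseteq\bigcup_W T_W$.

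**Summaries.** For each small cluster $U$ we store $\delta(U)$ and a graph $H_U$ with terminal set $T_U$, called its *summary*. Its vertices are vertices of $G_U$ or auxiliary vertices of weight $c$. It has at most $a$ vertices, where $a=O((cb)^3)$ is the bound of Lemma 4 for $b+2$ terminals.

For a leaf, $H_U=G_U$. Otherwise let $F_U$ be the union of the summaries of the pieces of $U$. We never construct $F_U$. Declare a vertex blocked if more than $b$ pieces carry it. Unblocked vertices have degree at most $p=ab$. Obtain $H_U$ by applying Lemma 5 and then Lemma 4 to $(F_U,T_U)$.

**Probes.** When a vertex $v$ is probed, we know one piece whose summary contains it. If $v$ is not a terminal of that piece, no other piece contains it.

Otherwise, search from piece to piece along links labelled $v$ that stay inside $U$. Start from the known piece and from the inner ends of all links of $\delta(U)$ labelled $v$. By (S), this reaches every piece carrying $v$. Stop if $b+1$ pieces are found.

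Walking up $\mathcal T$ determines whether a node is in $U$ and which piece contains it. Hence $H_U$ can be computed from the data of its descendants in $\mathrm{poly}(c,b,\log n)$ time.

**Updates.** We recover boundaries by syndrome decoding, as in [6, 15]. Give each link $e$ a distinct nonzero identifier $x_e$ in a field of characteristic two and size $n^{O(1)}$. Every cluster stores
$$\sum_{e\in\delta(U)}(x_e,x_e^2,\dots,x_e^{2b}).$$
This is the sum of the vectors of its children. If $U$ is small, BCH decoding recovers $\delta(U)$ deterministically in $\mathrm{poly}(b,\log n)$ time.

After a batch, mark every cluster that was created or removed, or whose parent or weight changed. Also mark every leaf whose links changed. Then mark all their ancestors in the old and new forests. This marks $n^{o(1)}$ clusters per link update, amortized. The data of unmarked clusters remain valid.

Process the marked clusters bottom-up. Correct each vector by the contributions of its marked old and new children, and recompute the boundary and summary if the cluster is small.

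**Queries.** Temporarily recompute the summaries of the small ancestors of the two homes, with the enlarged terminal sets. Find a minimum-weight $s$–$t$ cut in the root summary, and return it if its weight is less than $c$. The root has terminal set $\{s,t\}$, so correctness follows from the next two claims.

*Claim 1. For every cheap signing of $H_U$, some signing of $G_U$ has the same trace and cut.*

This is trivial for leaves. Otherwise, part (a) of Lemmas 4 and 5 gives such a signing of $F_U$. Its restriction to the summary of each piece is cheap. Apply induction to the pieces, and glue the resulting signings using (∗).

*Claim 2. Let $\sigma$ be the signing given by an $X$-colouring of $Y$ with $w(X)<c$ and at most $k$ bichromatic links. For every small $U\subseteq Y$, some signing of $H_U$ has the same trace as $\sigma|_{G_U}$ and no greater cost.*

This is trivial for leaves. Extend the colouring to $\mathcal T$ by Tool B. There are at most $b$ bichromatic tree edges, and each lies above a small cluster. By symmetry assume that $U$ has colour $+$.

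Call a piece *clean* if no tree edge directly above it or anywhere below it is bichromatic. At most $b$ pieces are not clean. The clusters strictly between a piece and $U$ are not small, so they have colour $+$. Therefore all leaves of a clean piece have colour $+$.

For each clean piece $W$, sign $H_W$ by $\sigma$ on $T_W$ and by $+$ elsewhere. This is a signing of cost zero, since $\sigma$ has no negative vertex in $G_W$. For the other pieces use induction. By (∗), these signings combine to a signing of $F_U$ with the required trace and cost.

Its negative vertices lie in at most $b$ summaries, so there are at most $p$ of them. None is carried by a clean piece, so none is blocked. Part (b) of Lemmas 5 and 4 completes the induction. ∎

### Proof of Theorem 1

Subdivide every edge of $G$. Give subdivision vertices weight $1$ and original vertices weight $c$. Form a splitting of this graph as follows. Each subdivision vertex has one copy. Each original vertex becomes a path consisting of its home and one copy per incident edge.

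The maximum degree is at most $3$, and an update changes $O(1)$ links. The components correspond to those of $G$. If $s$ and $t$ lie in different components, answer $0$.

Cuts of weight less than $c$ are exactly the edge cuts of $G$ of size less than $c$. Each has a colouring with at most one bichromatic link per cut edge. Apply Proposition 6 with $k=\max(3,c)$. ∎

## 5. Vertex connectivity

If a cut vertex is replaced by an arbitrary path of copies, the two sides of the cut may alternate many times along the path. We construct a better splitting in rounds, each of which reduces the number of high-degree nodes. The use of Euler tours of low-degree forests is inspired by Duan and Pettie [7].

Put
$$L=\left\lceil\sqrt{\log n/\log(c\log n)}\right\rceil,\qquad r=\lceil C\,cL\log n\rceil,$$
where $C$ is a sufficiently large constant.

### 5.1 Two subroutines

The first is a fault-tolerant certificate in the style of [5, 18].

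**Lemma 7.** Let $\mathcal K$ be a family under insertions and deletions, where each member $K$ has an associated set $N(K)\subseteq B$ of at most $r$ vertices. In $\mathrm{poly}(r,\log n)$ amortized time one can maintain a subfamily of at most $|B|\,\mathrm{poly}(r,\log n)$ *kept* members with the following property.

Let $K\in\mathcal K$ and $u,v\in N(K)$. Forbid at most $r$ objects, each a vertex other than $u,v$ or a member other than $K$. Then there is a sequence $u=v_0,K_1,v_1,\dots,K_\ell,v_\ell=v$ with no forbidden object, in which each $K_j$ is kept and $v_{j-1},v_j\in N(K_j)$.

*Proof.* Give all vertices and members distinct integer identifiers of size $n^{O(1)}$. Consider each prime $\pi$ among the first $O(r\log n)$ primes, and each set $I$ of at most three residues modulo $\pi$. Form a multigraph with an edge $uv$ owned by $K$ whenever $u,v\in N(K)$ and the identifiers of $u,v,K$ all lie in $I$ modulo $\pi$. Maintain a spanning forest of each multigraph, and keep the owners of forest edges. The size and time bounds follow from Tool C.

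There are at most $3r$ differences between an identifier of $u$, $v$ or $K$ and a forbidden identifier. Together they have $O(r\log n)$ prime divisors, so one of our primes divides none of them. For this prime, let $I$ consist of the residues of $u,v,K$. The corresponding multigraph contains $uv$ and uses no forbidden object. Its forest supplies the sequence. ∎

The second adapts the dynamic expander decomposition of [2].

**Lemma 8.** Let $\Gamma$ be an initially empty simple graph under $n^{O(1)}$ edge updates, with at most $N$ nonisolated vertices at any time. With high probability, in polylogarithmic amortized time one can explicitly maintain a partition of its edges into *parts* $J$ such that:

- $\sum_J|V(J)|\le rN\,\mathrm{polylog}\,n$;
- each part is a single edge, or satisfies $|\delta_J(S)|\ge(r+1)|S|$ for every $S\subseteq V(J)$ with at most half its volume.

*Proof.* Store the edges in $O(\log n)$ buckets, merged as in a binary counter on the number of insertions. Each insertion takes part in $O(\log n)$ merges.

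When a bucket is built, apply Tool D(1) repeatedly to the edges not yet inside an expander. This partitions its edges into $\phi$-expanders whose vertex counts sum to $O(N\log n)$. Run Tool D(2) on each expander. Its remaining edges form a part.

Let $d=6(r+1)/\phi$. Whenever a vertex has positive degree less than $d$ in such a part, delete its edges from that part. Call these deletions *artificial*, and deletions from $\Gamma$ *real*. If an expander would exceed its deletion limit, remove all its edges. Every surviving part is a $\phi/6$-expander of minimum degree at least $d$, so it has the required expansion.

Call an edge *expelled* if it leaves its expander without being deleted from $\Gamma$. An expander built on $\nu$ vertices receives at most $d\nu$ artificial deletions. After $g$ real deletions it has therefore expelled at most $10(g+d\nu)/\phi$ edges.

The first $\lceil10d\nu/\phi\rceil$ expelled edges stay in the bucket as single-edge parts. Later ones are treated as new insertions. So there are at most $10/\phi$ reinsertions per real deletion, amortized.

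Each edge costs polylogarithmic time in each bucket construction, including any later pruning. Finally, each expander accounts for $O(d\nu/\phi)$ in $\sum_J|V(J)|$, and the values $\nu$ sum to $O(N\log^2n)$. ∎

### 5.2 The construction

Choose independent random sets $R_0,\dots,R_{L-1}$, each containing every vertex of $G$ independently with probability $1/(2cL)$. These sets never change.

Let $\rho=(c\log n)^{O(1)}$ be large enough for Lemmas 9 and 11. The bounds it must dominate do not depend on the following thresholds:
$$\Delta=\lceil2\rho\,n^{1/L}\rceil,\qquad \Delta_i=2^i\Delta .$$

Two vertices $s,t$ are *marked*, and a query changes the marks. We construct splittings $A_0,\dots,A_L$ of $G$. The graph $A_0$ is the subdivision of $G$, with one copy per vertex.

At level $i$ we maintain a set $B_i$ of vertices, identified with their homes. It contains every home of degree greater than $2\Delta_i$ in $A_i$, and no home of degree at most $\Delta_i$.

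A *block* is a component of $A_i-B_i$. A *port* of a block $K$ is a link from $K$ to $B_i$, and $N(K)$ is the set of labels of its ports. No two homes are adjacent, so every link at $B_i$ is a port. List the ports of each block in the order of an Euler tour of a spanning tree of the block.

An *anchor port* is a port whose label is in $R_0\cup\dots\cup R_i$. A block with no anchor port is *free*, and its whole list is one *segment*. In any other block, cut the list just before each anchor port except the first. Each resulting segment contains exactly one anchor port, whose label is the segment's *anchor*.

Lemma 11 shows that, with high probability, **every segment has at most $r$ distinct labels**. Assume this for now. We obtain $A_{i+1}$ from $A_i$ in three steps.

1. **Strands.** For each segment and each label $v$ in it, detach the segment's ports labelled $v$ from the home of $v$. Attach each to its own new copy of $v$, and join these copies into a path in list order. This path is a *strand*, and its first node is its *head*.

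2. **Free blocks.** Apply Lemma 7 to the free blocks. Also keep any free block containing the home of $s$ or $t$. For each kept block, join each head to the corresponding home. The other free blocks are *dropped*: their heads are not joined to homes.

3. **Other blocks.** A strand has *type* $(v,y)$ if its label is $v$ and its segment has anchor $y$. For each type that occurs, create a new copy $z_{vy}$ of $v$, called a *hub*. Join all heads of this type into a path ending at $z_{vy}$, in any order.

   Let $\Gamma$ be the simple bipartite graph with an edge from a left vertex $v$ to a right vertex $y$ for each occurring type $(v,y)$. Apply Lemma 8 to $\Gamma$. For each part $J$ and left vertex $v$ of $J$, join the hubs $z_{vy}$ with $vy\in J$ into a path ending at the home of $v$, in any order.

### 5.3 Structure and degrees

**Lemma 9.** Each $A_i$ is a splitting in which every node other than a home has degree at most $4$. In passing to $A_{i+1}$, each dropped block and its strands become a separate component, and the rest of each component stays connected. Moreover,
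$$B_{i+1}\subseteq B_i,\qquad |B_i|\le n_i:=n(\rho/\Delta)^i .$$
In particular, $A_L$ has maximum degree at most $2\Delta_L$.

*Proof.* New nodes have degree at most $4$, and old nodes outside $B_i$ keep their degrees.

In a block that is not dropped, each former port labelled $v$ is still connected to the home of $v$ by links labelled $v$. In a dropped block, all ports labelled $v$ lie on one strand. These facts preserve (S). Lemma 7, with nothing forbidden, shows that the neighbours of a dropped block remain connected. New links never join different components of $A_i$.

A home outside $B_i$ has degree at most $2\Delta_i=\Delta_{i+1}$ in both $A_i$ and $A_{i+1}$. Hence it is outside $B_{i+1}$.

In $A_{i+1}$, a home in $B_i$ has one link for each kept block adjacent to it, and one for each part containing it as a left vertex. By Lemmas 7 and 8, these degrees sum to at most $\rho n_i$. Thus $|B_{i+1}|\le\rho n_i/\Delta$. Since $n_L<1$, the set $B_L$ is empty. ∎

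### 5.4 Preservation of cuts

Assume that $s$ and $t$ are connected in $G$. Let $Y_i$ be the component of $A_i$ containing their homes, which exists by Lemma 9. Put $G_i=G_{Y_i}$. Then $G_0\supseteq G_1\supseteq\dots\supseteq G_L$.

For a block $K\subseteq Y_i$, call a vertex of $G_K$ outside $N(K)$ *private* to $K$. By (S), all nodes of $Y_i$ carrying a private vertex lie in $K$. It follows by induction that $Y_i$ contains the home of every vertex of $G_i$. In particular, the home of a private vertex lies in its block.

Call $X\subseteq V(G_i)$ *$i$-admissible* if $|X|\le r$ and $X$ avoids $R_0\cup\dots\cup R_{i-1}$. In an $X$-colouring, call a link *bad* if it is bichromatic and is not incident with the home of a vertex of $X$. Define
$$B_{-1}=V(G),\qquad k_0=0,\qquad k_{i+1}=11r^2(k_i+2r\Delta_i).$$

**Lemma 10.** Let $X$ be $i$-admissible, and let $\chi$ be an $X$-colouring of $Y_i$.

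- (a) If $i\ge1$, some $X$-colouring of $Y_{i-1}$ agrees with $\chi$ on their common nodes.
- (b) The copies of vertices of $X$ can be recoloured so that at most $k_i$ links are bad. If $X\subseteq B_{i-1}$, they can be recoloured so that no link is bad.

*Proof.* At level $0$, every link is incident with the home of its label, so no link is bad. Assume (b) at level $i$. We first prove a fact about free blocks.

*Claim. If $K\subseteq Y_i$ is free, then any two distinct $u,v\in N(K)$ are joined by a path in $G_K$ whose inner vertices are private to $K$.*

Consider the equivalence relation on the edges of $G_K$ generated by sharing a private vertex. Suppose it has at least two classes. Colour the edge nodes of one class and the copies of their private ends $-$. Colour all other nodes of $Y_i$ with $+$. This is an $N(K)$-colouring.

Since $K$ is free, $N(K)$ is $i$-admissible. Also $N(K)\subseteq B_i\subseteq B_{i-1}$. By (b), we can eliminate all bad links without recolouring edge nodes. This is impossible, because $K$ is connected, contains no home of $N(K)$, and has edge nodes of both colours. So there is at most one class.

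Now follow a path from the home of $u$ through $K$ to the home of $v$. Link labels can change only at edge nodes. Hence $G_K$ has an edge at $u$ and an edge at $v$. These edges are equivalent, which proves the claim.

Let $X$ be $(i+1)$-admissible, and let $\chi$ be an $X$-colouring of $Y_{i+1}$.

**Part (a).** Take a dropped block $K\subseteq Y_i$ and vertices $u,v\in N(K)\setminus X$. For each $x\in X$, forbid $x$ if $x\in B_i$. Otherwise forbid the block containing its home, if that block is free. This block is not $K$, because the home of $x$ lies in $Y_{i+1}$.

Lemma 7 and the claim give a $u$–$v$ walk in $G_{i+1}-X$. So all vertices of $N(K)\setminus X$ have the same colour. Give that colour to every node of $K$, choosing arbitrarily if $N(K)\subseteq X$. Doing this for all dropped blocks gives the required colouring of $Y_i$.

**Part (b).** Apply (b) at level $i$ to the colouring just obtained. Let $j$ be the resulting number of bichromatic links inside blocks of $Y_i$. Each is either bad or incident with a home of $X\setminus B_i$. Hence
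$$j\le k_i+2r\Delta_i,\qquad\text{and } j=0\text{ if }X\subseteq B_i. \tag{2}$$

Use these colours for the old nodes of $Y_{i+1}$. Give each new copy of $v\notin X$ the colour of $v$. Define the colour of a port to be that of its end in the block. For $x\in X\cap B_i$, give each strand node the colour of its port, and give each hub $z_{xy}$ the colour of $y$. The latter is defined because anchors are not in $X$. The result differs from $\chi$ only on copies of $X$.

The reattached ports are monochromatic. So every new bad link joins two copies of some $x\in X\cap B_i$.

An Euler tour traverses each tree link twice. Therefore colours change at most $2j$ times in total along the port lists. At most $2j$ segments are *mixed*, meaning that they contain both colours. In an unmixed segment with an anchor, all ports have the anchor's colour.

Fix $x\in X\cap B_i$ and count its new bad links.

*Strands.* Each bichromatic strand link spans a different colour change. There are at most $2j$ such links.

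*Paths through heads.* A head can differ in colour from its hub only if its segment is mixed. There are at most $2j$ such heads for $x$, giving at most $4j$ bichromatic links.

*Paths through hubs.* Every part is connected, so the parts containing $x$ involve only vertices of $G_{i+1}$. Colour their vertices as in $G_{i+1}$, leaving those of $X$ uncoloured. An edge of $\Gamma$ with oppositely coloured ends comes from a mixed segment. So there are at most $2jr$ such edges.

A single-edge part contributes no bad link. In any other part $J$, let $S$ be the colour class of smaller volume. At least $(r+1)|S|$ edges leave $S$. Since $\Gamma$ is simple, at most $r|S|$ of them go to uncoloured vertices. Thus $J$ has at least $|S|$ edges with oppositely coloured ends.

On the path of $x$ in $J$, at most $|S|$ hubs have the colour of $S$. This path therefore has at most $2|S|$ bad links. The parts are edge-disjoint, so these paths contribute at most $4jr$ bad links in total.

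Summing over $x$ and adding the old links gives at most
$$j+r(2j+4j+4jr)\le11r^2j$$
bad links. Both assertions now follow from (2). ∎

### 5.5 Maintenance

**Lemma 11.** With high probability, every segment always has at most $r$ labels, and $A_{i+1}$ can be maintained with amortized time at most $\rho$ per link change of $A_i$ or change of marks. In particular, each such change causes at most $\rho$ link changes of $A_{i+1}$, amortized.

*Proof.* For each operation, process the levels in order. At level $i$, apply the net change of $A_i$ one link at a time, deletions first. Every intermediate graph is a subgraph of the old or the new $A_i$. Thus the bound $|B_i|\le n_i$ holds throughout, and Lemma 8 applies with $N=2n_i$.

A home enters $B_i$ when its degree exceeds $2\Delta_i$, and leaves when its degree falls to $\Delta_i$. Implement a switch by deleting its links, changing its status, and reinserting them. At least $\Delta_i$ updates at that home precede each switch, so the amortized overhead is constant.

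Maintain a spanning forest of $A_i-B_i$ by Tool C, treating ports as pendant leaves. An update causes $O(1)$ splits and concatenations of port lists.

Store the lists in balanced trees. Each tree vertex records its first and last anchor port. If it has at most $r$ labels, it also records the first and last port of each label. These records determine the segment boundaries. They also give the first and last port of each label in any interval of a segment, in $\mathrm{poly}(r,\log n)$ time.

A split or concatenation changes $O(1)$ segments, and each new segment consists of $O(1)$ intervals of old ones. So it changes $O(r)$ strand links, heads and types, and $O(1)$ free blocks. Pass these changes to the structures of Lemmas 7 and 8.

The paths in step 3 are linked lists, so moving a head or hub changes $O(1)$ links. Changing whether a block is kept changes at most $r$ links. A change of marks affects $O(1)$ blocks. The amortized cost is therefore $\mathrm{poly}(r,\log n)$, independently of $\Delta$.

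It remains to bound the labels in a segment. Since $\rho^L=n^{O(1)}$, only $n^{O(1)}$ intervals of port lists ever occur. The exponent does not depend on $C$ for large $n$.

The lists at level $i$ depend only on the operations and on the lower levels, so they are independent of $R_i$. An interval with at least $(r-1)/2$ labels avoids $R_i$ with probability at most $\exp(-(r-1)/(4cL))$. For large $C$, a union bound excludes all such intervals with high probability. A segment consists of at most one anchor port and two intervals without anchor ports. So it has at most $r$ labels. ∎

### 5.6 Proof of Theorem 2

Give weight $c$ to the vertices of $R=\bigcup_iR_i$ and weight $1$ to the others. Apply Proposition 6 to $A_L$ with
$$k=k_L+2r\Delta_L=(c\log n)^{O(L)}n^{1/L}.$$

Consider a query $(s,t)$. If the edge $st$ is present, delete it temporarily, add one to the answer, and truncate at $c$. If $s$ and $t$ are disconnected, which Tool C detects, the answer is $0$. Otherwise mark them and query Proposition 6.

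*Every returned cut is valid.* A returned cut has weight less than $c$. It therefore avoids $R$ and has fewer than $c\le r$ vertices, so it is $L$-admissible. Repeated use of Lemma 10(a) shows that it separates $s$ from $t$ in $G_0$, and hence in $G$.

*A minimum cut is found.* Suppose that $\kappa(s,t)<c$, and fix a minimum cut $X^*$ of $G$. It avoids $R$ with probability at least $1/2$. In that event, $X=X^*\cap V(G_L)$ is an $L$-admissible $s$–$t$ cut of $G_L$.

By Lemma 10(b), it has a colouring with at most $k_L$ bad links. By Lemma 9, at most $2r\Delta_L$ further links meet its homes. Proposition 6 therefore returns a cut of size at most $|X^*|$.

Run $O(\log n)$ independent copies and take the smallest cut returned. Answer $c$ if none is returned. All answers are correct with high probability.

By Lemma 11, an operation causes $\rho^{O(L)}$ link changes in $A_L$, amortized. A pool of $(n+m+q)\rho^{O(L)}$ nodes suffices. The amortized time is
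$$\rho^{O(L)}\,\mathrm{poly}(c,k)\,n^{o(1)}
=(c\log n)^{O(L)}\,n^{O(1/L)}\,n^{o(1)}
=2^{O(\sqrt{\log n\log c})}\,n^{o(1)}. \qquad∎$$

## 6. Global connectivity and optimality of the range

**Proof of Corollary 3.** For each $j\le c$, keep a stack of vertex pairs with this invariant: every cut of size less than $j$ has some pair of the stack on opposite sides. Here a cut includes the choice of its two nonempty sides.

For edge connectivity, start with all pairs containing one fixed vertex. For vertex connectivity, start with all pairs containing one of $j$ fixed vertices. One of these vertices lies outside any separator of size less than $j$, so the invariant holds.

When an edge $uv$ is deleted, push $(u,v)$ on every stack. Any new cut of size less than $j$ separates $u$ from $v$. Insertions create no new cut of that size.

After each update, pop stack $j$ while its top pair has connectivity at least $j$. In the vertex case, also pop the top pair if it is adjacent. This preserves the invariant. Afterwards, the stack is empty exactly when $G$ has no cut of size less than $j$.

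The total number of queries is $O(c^2n+cq)$, and they depend only on the updates and the values returned. Both time bounds absorb a factor polynomial in $c$. ∎

The following routine reduction shows that the range $c=n^{o(1)}$ cannot be extended.

**Proposition 12.** Assume the OMv conjecture and fix $0<\varepsilon\le1$. For $c=\lceil n^\varepsilon\rceil$, neither pairwise query problem admits $n^{o(1)}$ amortized time.

*Proof.* The conjecture implies the following [12]. Given an $N\times N$ Boolean matrix $M$ and $N$ online vector pairs $(u,v)$, the Boolean products $u^{\mathsf T}Mv$ cannot all be computed in time $O(N^{3-\gamma})$, for any fixed $\gamma>0$.

Divide $M$ into $\ell\times\ell$ submatrices, with $\ell=\Theta(N^{\varepsilon/2})$. Give each submatrix its own graph, with vertices $s,t$, one vertex per row and column, and an edge $ij$ for each 1-entry. Call a row or column *active* if its entry in $u$ or $v$ is 1.

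For vertex connectivity, join $s$ to all rows and all inactive columns. Join $t$ to all columns and all inactive rows. Then $\kappa(s,t)$ exceeds the number of inactive vertices exactly when a 1-entry has an active row and an active column.

For edge connectivity, instead add edges $sj$ and $it$ for each 1-entry $ij$. Join $s$ twice to each active row, and $t$ twice to each active column. Subdivide parallel edges. The three edges of an entry contribute $3$ to a cut if $i$ is on the side of $s$ and $j$ is on the side of $t$, and contribute $1$ otherwise. So $\lambda(s,t)$ exceeds the number of 1-entries exactly when a 1-entry has an active row and an active column.

Pad the union of these graphs to $n=\Theta(N^2)$ vertices. All queried values are $O(\ell^2)$, which is less than $c$ for large $N$. The $N$ rounds use $O(N^3/\ell)$ operations. Amortized time $n^{o(1)}$ would therefore contradict the conjecture. ∎

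## References

1. F. Adena, M. Henzinger, C. Kern, D. Rutschmann. Incremental exact vertex connectivity. arXiv:2610.21531, 2026.
2. A. Bernstein, J. van den Brand, M. Probst Gutenberg, D. Nanongkai, T. Saranurak, A. Sidford, H. Sun. Fully-dynamic graph sparsifiers against an adaptive adversary. ICALP 2022.
3. P. Chalermsook et al. Vertex sparsification for edge connectivity. SODA 2021.
4. N. I. Christiansen, E. Rotenberg. Deterministic incremental triconnectivity in $O(\log^2 n)$ worst-case time. arXiv:2610.32721, 2026.
5. M. Dinitz, R. Krauthgamer. Fault-tolerant spanners: better and simpler. PODC 2011.
6. Y. Dodis, R. Ostrovsky, L. Reyzin, A. Smith. Fuzzy extractors: how to generate strong keys from biometrics and other noisy data. SIAM J. Comput., 2008.
7. R. Duan, S. Pettie. Connectivity oracles for graphs subject to vertex failures. SIAM J. Comput., 2020.
8. A. El-Hayek, M. Henzinger, J. Li. Deterministic and exact fully-dynamic minimum cut of superpolylogarithmic size in subpolynomial time. SODA 2026.
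9. D. Eppstein, Z. Galil, G. F. Italiano, A. Nissenzweig. Sparsification—a technique for speeding up dynamic graph algorithms. J. ACM, 1997.
10. G. Goranci, H. Räcke, T. Saranurak, Z. Tan. The expander hierarchy and its applications to dynamic graph algorithms. SODA 2021; arXiv:2005.02369.
11. M. Henzinger, V. King. Randomized fully dynamic graph algorithms with polylogarithmic time per operation. J. ACM, 1999.
12. M. Henzinger, S. Krinninger, D. Nanongkai, T. Saranurak. Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture. STOC 2015.
13. J. Holm, K. de Lichtenberg, M. Thorup. Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and biconnectivity. J. ACM, 2001.
14. J. Holm, W. Nadara, E. Rotenberg, M. Sokołowski. Fully dynamic biconnectivity in $\tilde O(\log^2 n)$ time. STOC 2025.
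15. T. Izumi, Y. Emek, T. Wadayama, T. Masuzawa. Deterministic fault-tolerant connectivity labeling scheme. PODC 2023.
16. W. Jin, X. Sun. Fully dynamic $s$-$t$ edge connectivity in subpolynomial time. FOCS 2021; arXiv:2004.07650.
17. W. Jin, X. Sun, M. Thorup. Fully dynamic min-cut of superconstant size in subpolynomial time. SODA 2024.
18. Karthik C. S., M. Parter. Deterministic replacement path covering. SODA 2021.
19. Y. Kenneth-Mordoch, R. Krauthgamer. Fully dynamic edge connectivity in $\tilde O(n^{12/13})$ time. arXiv:2607.10689, 2026.
20. T. Koana, S. Kumabe. A deterministic polynomial kernel for Odd Cycle Transversal. arXiv:2609.29141, 2026.
21. S. Kratsch, M. Wahlström. Representative sets and irrelevant vertices: new tools for kernelization. FOCS 2012; J. ACM, 2020. Theorem numbers refer to the arXiv version of June 2012.
22. Y. P. Liu. Vertex sparsification for edge connectivity in polynomial time. ITCS 2023; arXiv:2011.15101.
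23. P. Sankowski. Faster dynamic matchings and vertex connectivity. SODA 2007.
24. T. Saranurak, D. Wang. Expander decomposition and pruning: faster, stronger, and simpler. SODA 2019.
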